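\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\Hol}{\mathcal O}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\db}{\bar\partial}
\newcommand{\DO}{\mathcal D(\overline\Omega)}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Optimal regularity and the analytic CST theorem]{Optimal regularity for systems with constant coefficients and the analytic Chevalley--Shephard--Todd theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P(D)$ be an arbitrary matrix of differential operators with constant coefficients on $\R^n$. The theorem of Ehrenpreis, Malgrange and Palamodov solves $P(D)u=f$ on a convex set whenever $f$ satisfies the compatibility conditions, but it does not say how smooth $u$ can be. We attach to $P$ a semialgebraic function on $\C^n$, and two rational numbers $\gamma_0$ and $\gamma_1$ which measure its decay. We show that the best gain of derivatives in the interior of any convex set is exactly $\gamma_0$. Up to the boundary of a smooth strongly convex domain, every gain below $\gamma_1$ is possible and no gain above $\gamma_1$ is. In $L^2$ weighted by any positive power of the distance to the boundary, the system is solvable if and only if $\gamma_1\ge0$. The proofs rest on a division theorem with uniform bounds, whose proof resembles in part that of the analytic Chevalley--Shephard--Todd theorem of Biswas, Datta, Ghosh and Shyam Roy.
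\end{abstract}

\maketitle

\section{Introduction}

For $n\geq2$, let $P\neq0$ be a $J\times K$ matrix of polynomials of degree at most $m$ in $n$ variables, and put $D=-i\partial/\partial x$. We study the regularity of solutions of the system
\begin{equation}\label{sys}
P(D)u=f
\end{equation}
on a convex open set $\Omega\subseteq\R^n$. We call $f$ \emph{compatible} if $v(D)f=0$ for every row $v$ of polynomials with $vP=0$. This condition is necessary for solvability. By the theorem of Ehrenpreis, Malgrange and Palamodov \cite{E,M,P}, it is also sufficient among smooth functions and among distributions; see also \cite[Section 7.6]{H2}. The problem considered here is the following: \emph{if $f$ has $s$ derivatives in $L^2$, how many can $u$ be made to have?}

The case of a single operator is the model. H\"ormander gave the exact answer in terms of the function $\widetilde P=(\sum_\nu|\partial^\nu P|^2)^{1/2}$; see \cite{H1} and \cite[Chapter 10]{H3}. When there are no compatibility conditions, the problem is dual to an a priori inequality for test functions, and such inequalities for systems were studied by Fuglede \cite{F}. In the presence of compatibility conditions, the general proofs lose a finite number of derivatives, which depends on the choices made and is not identified.

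Up to the boundary the problem is harder, and ellipticity does not decide it. The Cauchy--Riemann system gains one derivative in the interior, but only half a derivative at a strongly convex boundary \cite{K}. Spencer proposed to extend this $L^2$ theory to general overdetermined systems \cite{Sp}, and Sweeney found that the basic estimate can fail \cite{Sw}. Sufficient conditions were given by MacKichan \cite{Mac} and by Guillemin and Sternberg \cite{GS}. Systems without complex characteristics have the full gain, by the work of Smith \cite{Sm}; for recent developments see Isett, Mao, Oh and Tao \cite{IMOT}. As far as we know, the optimal gain has not been determined for a general system \eqref{sys}, either in the interior or at the boundary.

The answer is expressed by one function. Write $\zeta=\xi+i\eta\in\C^n$ and $\jb{\zeta}=(1+|\zeta|^2)^{1/2}$. Let $L(\eta)$ be the positive matrix with $L(\eta)^2=\jb\eta I+\eta\eta^t$. For a polynomial $g$, put
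\[
\|g\|_\zeta=\sup\{|g(\zeta+L(\eta)w)|:w\in\C^n,\ |w|\le1\}.
\]
This is the supremum over an ellipsoid of size about $\jb\eta$ in the direction of $\eta$ and $\jb\eta^{1/2}$ in the other directions. Let $R=\C[z_1,\dots,z_n]$, $T=P^t$ and $N=TR^J\subseteq R^K$. For suitable integers $\ell$ and $\mu$, depending only on $n,J,K,m$, we set
\begin{equation}\label{b}
b(\zeta)=\sup_{g}\ \inf\big\{\|v\|_\zeta: Tv=cg,\ c(\zeta)=1,\ \|c\|_\zeta\le\mu\big\}.
\end{equation}
Here $g$ runs over the elements of $N$ of degree at most $\ell$ with $\|g\|_\zeta\le1$, while $v\in R^J$ and $c\in R$ have degree at most $\mu$. Thus $b$ is defined by a finite dimensional problem. Let $\gamma_1$ be the largest $\gamma$ for which $\jb\zeta^\gamma b(\zeta)$ is bounded on $\C^n$. Let $\gamma_0$ be the largest $\gamma$ for which it is bounded on every strip $|\eta|\le\lambda$. Both numbers exist and are rational (Proposition \ref{exp}). Our results are as follows.

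\begin{enumerate}
\item[1.] \textsf{Regularity in the interior.} On a non-empty convex open set, every compatible $f\in H^s_{\rm loc}$ admits a solution $u\in H^{s+\gamma}_{\rm loc}$ if and only if $\gamma\le\gamma_0$; see Theorem \ref{interior}.

\item[2.] \textsf{Regularity up to the boundary.} On a smooth strongly convex domain $\Omega$, every compatible $f\in H^s(\Omega)$ admits a solution in $H^{s+\gamma}(\Omega)$ if $\gamma<\gamma_1$, and this is false if $\gamma>\gamma_1$. For each $\alpha>0$, the system is solvable in $L^2(\Omega,\operatorname{dist}(x,\partial\Omega)^\alpha)$ if and only if $\gamma_1\ge0$; see Theorem \ref{boundary}. We do not decide the endpoint $\gamma=\gamma_1$ in the unweighted spaces $H^s(\Omega)$.

\item[3.] \textsf{Examples.} For the Cauchy--Riemann system in several complex variables and the Cauchy--Fueter system in several quaternionic variables, $\gamma_0=1$ and $\gamma_1=1/2$. There are elliptic systems of first order for which $\gamma_1$ is as negative as we please; see Section \ref{examples}.
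\end{enumerate}

We end this section with some words on the method. Biswas, Datta, Ghosh and Shyam Roy \cite[Theorems 3.2 and 3.12]{BDGS} showed that a basis of the polynomials over the invariants of a pseudoreflection group remains a basis for holomorphic functions. They compute the coefficients by Cramer's rule and show that these stay holomorphic where the determinant vanishes. They then use the coefficients to turn a module of functions into a module of vector-valued functions on the base of the finite map \cite[Section 6]{BDGS}. We take two similar steps, using Cramer's rule and classical Weierstrass division, for an arbitrary polynomial module, one variable at a time. The additional point is that the columns in Cramer's rule can be chosen with a determinant which is bounded below. The resulting estimate (Theorem \ref{div}) does not depend on the module. It is therefore invariant under affine maps, and holds on all the ellipsoids above with a single constant.

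An induction of similar shape, with fixed generators and a polynomial loss, occurs in \cite[Section 7.6]{H2}. Theorem \ref{div} is also close in spirit to the Gaussian division estimates which Ding, Fang and Tang \cite{DFT} use, together with the Hilbert scheme, for the essential normality of polynomial submodules. For us it is a tool. To pass from local to global division we use the weighted formulas of Berndtsson and Andersson \cite{BA,An}. These were first applied to the fundamental principle by Berndtsson and Passare \cite{BP}.

\section{Preliminaries}

We collect the notation and the known results that are needed. The letters $C$ and $c$ denote positive constants, except where $c$ is introduced as a polynomial or an integer. We write $A\approx B$ if $cB\le A\le CB$. The product $x\cdot z$ is bilinear.

\subsection{Modules of polynomials}
Let $\B$ be the open unit ball of $\C^n$, and $\|g\|=\sup_\B|g|$. For a submodule $N\subseteq R^r$, let $N_d$ be the space of its elements of degree at most $d$. For an open set $U$, let $N\cdot\Hol(U)$ be the set of finite sums $\sum h_ig_i$ with $h_i\in\Hol(U)$ and $g_i\in N$. We use three standard facts.
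\begin{enumerate}
\item[(A)] (Hermann \cite{He}; see also \cite{Se}.) The kernel of a polynomial matrix is generated in a degree bounded in terms of $n$ and the size and degree of the matrix. An element of degree at most $d$ in its image has a preimage whose degree is bounded in terms of $d$ and the same data.
\item[(B)] If $A$ is a polynomial matrix, $U$ is convex and $F$ is a holomorphic solution of $AF=0$ on $U$, then $F\in(\ker A)\cdot\Hol(U)$. This follows from the flatness of convergent power series over $R$ and Cartan's Theorem B.
\item[(C)] For polynomials of bounded degree, the suprema over two fixed balls are equivalent norms. Also $\|g\|\,\|h\|\le C\|gh\|$ if $g$ is scalar. Both statements follow by compactness.
\end{enumerate}

\subsection{Cells}
The set $E(\zeta,\rho)=\zeta+\rho L(\eta)\B$ is called a \emph{cell}. We put $\vartheta(\eta)=\det L(\eta)$. Then
\[
I\le L(\eta)\le\sqrt2\jb\eta I,\qquad |L(\eta)^{-1}\eta|\le1,\qquad \vartheta(\eta)\approx\jb\eta^{(n+1)/2}.
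\]

\begin{lem}\label{slow}
If $\zeta'\in E(\zeta,1/2)$, then $\jb{\eta'}\approx\jb\eta$ and $\jb{\zeta'}\approx\jb\zeta$. Moreover, $L(\eta')L(\eta)^{-1}$ and its inverse are bounded.
\end{lem}
\begin{proof}
The first assertion follows from $|\zeta'-\zeta|\le\jb\eta/\sqrt2$. For the second, use $|L(\eta)w|^2=\jb\eta|w|^2+|\eta\cdot w|^2$ together with $|(\eta'-\eta)\cdot w|\le\frac12|L(\eta)w|$.
\end{proof}

So the cells define a slowly varying metric. By \cite[Theorem 1.4.10]{H3}, for every small $\rho$ there is a smooth partition of unity $\{\chi_a\}$ on $\C^n$ with $\operatorname{supp}\chi_a\subset E(a,\rho)$, with bounded overlap, and with $|L(\im a)\nabla\chi_a|\le C$.

We shall also need the polynomial $\pi_\zeta(z)=(1+\bar\zeta\cdot z)/\jb\zeta^2$. It satisfies $\pi_\zeta(\zeta)=1$, and $|\pi_\zeta-1|\le1/\sqrt2$ on $E(\zeta,1/2)$. The coefficients of $\pi_\zeta^k$ are $O(\jb\zeta^{-k})$. For real $z$,
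\begin{equation}\label{peetre}
|\pi_\zeta(z)|\le\jb z/\jb\zeta\le C\big(1+|L(\eta)^{-1}(z-\xi)|\big).
\end{equation}

\subsection{Sobolev spaces}
For a distribution $\varphi$ of compact support, put $\check\varphi(z)=\langle\varphi,e^{ix\cdot z}\rangle$. Then
\[
\langle P(D)u,\varphi\rangle=\langle u,T(-D)\varphi\rangle,\qquad (T(-D)\varphi)^\vee=T\check\varphi .
\]
The norm of $H^s(\R^n)$ is written $\|\cdot\|_s$. Let $\Omega$ be smooth and bounded. Then $H^s(\Omega)$ is the space of restrictions to $\Omega$, and its dual is the space $H^{-s}_{\overline\Omega}$ of elements of $H^{-s}(\R^n)$ supported in $\overline\Omega$. Both families are interpolation scales for $s\in\R$ \cite{CHM}. We write $d(x)=\operatorname{dist}(x,\partial\Omega)$, and $\DO$ for the smooth functions on $\R^n$ supported in $\overline\Omega$. We call $\Omega$ \emph{strongly convex} if it is bounded and convex, with a smooth boundary whose principal curvatures are positive.

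\subsection{An integral formula}
Fix $z\in\C^n$. On forms in the variable $\zeta$, let $\iota$ be contraction with $2\pi i\sum(\zeta_j-z_j)\partial/\partial\zeta_j$, and put $\nabla_z=\iota-\db$. This is an antiderivation with square zero. Suppose that $\Theta=\sum_{q=0}^n\Theta^q$, where $\Theta^q$ is a smooth, rapidly decreasing $(q,q)$-form, and that $\nabla_z\Theta=0$. Then
\begin{equation}\label{BA}
\Theta^0(z)=\int_{\C^n}\Theta^n.
\end{equation}
Indeed, the Bochner--Martinelli form $U$ satisfies $\nabla_zU=1-[z]$, where $[z]$ is the Dirac current \cite{An}. Formula \eqref{BA} is Stokes' theorem applied to $U\wedge\Theta$.

\section{Analytic division with uniform bounds}

The theorem below is the main result of this section. All constants in the section depend only on $n,r,m$.

\begin{thm}\label{div}
Given $n\ge0$, $r\geq1$ and $m\geq0$, there are $\ell\ge m$, $\varepsilon>0$ and $C$ with the following property. Let $N\subseteq R^r$ be any submodule generated in degree at most $m$, and let $f\in N\cdot\Hol(\B)$ be bounded. Then there are finitely many $g_i\in N_\ell$ and $h_i\in\Hol(\varepsilon\B)$ such that
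\[
f=\sum_i h_ig_i\ \text{ on }\varepsilon\B,\qquad \sum_i\|g_i\|\sup|h_i|\le C\sup_\B|f|.
\]
\end{thm}

The freedom to choose the $g_i$ is essential, as the generators $z_1$ and $z_1+tz_2$ show for small $t$. We prepare the proof with two lemmas, in which $n\geq 1$ and $j=nmr$.

\begin{lem}\label{minor}
If $N$ has rank $k\ge1$, there are $g_1,\dots,g_k\in N_j$ with $\|g_i\|\le1$ such that some $k\times k$ submatrix $\Lambda$ of $(g_1,\dots,g_k)$ satisfies $c_0\le\|\det\Lambda\|\le1$.
\end{lem}
\begin{proof}
Let $\nu(j)=\binom{j+n}{n}$. Since $N_m$ contains $k$ vectors independent over $R$, we have $\dim N_j\ge k\,\nu(j-m)$. Also
\[
\frac{\nu(j-m)}{\nu(j)}=\prod_{i=1}^n\Big(1-\frac m{j+i}\Big)\ge1-\frac{nm}{j+1}>1-\frac1r\ge1-\frac1k .
\]
So $N_j$ contains a subspace of dimension $(k-1)\nu(j)+1$.

Every subspace $W$ of $(R^r)_j$ of this dimension has rank at least $k$ over $R$. Otherwise the projection to some $k-1$ coordinates would be injective on $W$. Hence the largest norm of a $k\times k$ minor of $k$ vectors in the unit ball of $W$ is positive. It is a continuous function of $W$ on a Grassmannian, and so it has a positive minimum. The upper bound is Hadamard's inequality.
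\end{proof}

\begin{lem}\label{weier}
Let $\Delta$ be a polynomial of degree $e\le rj$ with $c_0\le\|\Delta\|\le1$. There are unitary coordinates $z=(z',t)$ in which the coefficient of $t^e$ in $\Delta$ is not zero, a number $\sigma\in[\frac14,\frac12]$ and a constant $\sigma'>0$, such that the following holds. Every $y\in\Hol(\B)$ has a unique decomposition
\[
y=\Delta q+y^\flat,\qquad y^\flat=\sum_{\nu<e}y_\nu(z')t^\nu\qquad(|z'|<\sigma',\ |t|<\sigma),
\]
with $q$ and $y_\nu$ holomorphic, in which $y^\flat/\Delta$ has no poles in $|t|\ge\sigma$. Moreover, $|y_\nu|\le C\sup|y|$, and $|q|\le C\sup|y|$ for $|t|\le\frac18$.
\end{lem}
\begin{proof}
Choose the $t$-axis so that the top homogeneous part of $\Delta$ does not vanish on it and $\sup_{|t|\le1}|\Delta(0,t)|\ge c_0/2$. Choose $\sigma$ at distance at least $\kappa=1/(8rj+8)$ from the moduli of the zeros of $\Delta(0,\cdot)$. If $a$ is such a zero, $|t|=\sigma$ and $|\tau|\le1$, then $|\tau-a|\le(1+2/\kappa)|t-a|$. Hence $|\Delta(0,t)|\ge 2c_1$ on $|t|=\sigma$, for a constant $c_1>0$. The gradient of $\Delta$ is bounded. So $|\Delta|\ge c_1$ for $|z'|\le\sigma'$ and $|t|=\sigma$, with a constant $\sigma'\le\frac12$. Put
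\[
q=\frac1{2\pi i}\oint_{|\tau|=\sigma}\frac{y(z',\tau)\,d\tau}{\Delta(z',\tau)(\tau-t)},\qquad
y^\flat=\frac1{2\pi i}\oint_{|\tau|=\sigma}\frac{y(z',\tau)}{\Delta(z',\tau)}\,\frac{\Delta(z',\tau)-\Delta(z',t)}{\tau-t}\,d\tau .
\]
The decomposition is Cauchy's formula, and the bounds are clear. For $|t|>\sigma$, the quotient $-y^\flat/\Delta$ is given by the first integral, so it has no poles there. Finally, the difference of two choices of $y^\flat$, divided by $\Delta$, is entire in $t$ and vanishes at infinity. This gives uniqueness.
\end{proof}

\begin{rem}\rm
Suppose that all the roots $t_1,\dots,t_e$ of $\Delta(z',\cdot)$ lie in $|t|<\sigma$. Then the $y_\nu$ are the coefficients of $y(z',t_1)$ in the basis $1,t_1,\dots,t_1^{e-1}$ over the symmetric functions of the roots. That they stay holomorphic when roots collide is a case of the analytic Chevalley--Shephard--Todd theorem for the symmetric group. The integral is the classical one of Weierstrass division. We use it because it gives bounds and allows roots outside the circle.
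\end{rem}

\begin{proof}[\textbf{Proof of Theorem \ref{div}}]
We use induction on $n$. The cases $n=0$ and $N=0$ are trivial. Take $g_1,\dots,g_k$ and $\Lambda$ from Lemma \ref{minor}, put $\Delta=\det\Lambda$, and use the coordinates of Lemma \ref{weier}.

For a vector $f$, let $\Lambda_i(f)$ be $\Lambda$ with its $i$-th column replaced by the corresponding $k$ entries of $f$. Put $Af=(\det\Lambda_i(f))_{i=1}^k$. Since $N$ has rank $k$, Cramer's rule gives
\begin{equation}\label{cramer}
\Delta f=\sum_{i=1}^k(Af)_i\,g_i
\end{equation}
for $f\in N$, and hence for $f\in N\cdot\Hol(\B)$. The module $M=AN\subseteq R^k$ contains $\Delta R^k$, because $Ag_i$ is $\Delta$ times the $i$-th basis vector. It has generators $y_\alpha$ of degree at most $m+rj$.

For a $\C^k$-valued polynomial $Y$ in $t$ of degree less than $e$, let $\Gamma Y$ be the vector of its $ke$ coefficients. For $\nu<e$, let $y_{\alpha\nu}\in M$ be the remainder of $t^\nu y_\alpha$ on division by $\Delta$ as a polynomial in $t$. This division does not raise the total degree. So the $\Gamma y_{\alpha\nu}$ generate a submodule $M'\subseteq\C[z']^{ke}$ in degree at most $m+2rj$. Every element of $M'$ is $\Gamma Y$ for some $Y\in M$.

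Now let $f$ be as in the theorem. Write $y=Af=\sum a_\alpha y_\alpha$ with $a_\alpha\in\Hol(\B)$. Let $y=\Delta q+y^\flat$ and $a_\alpha^\flat=\sum a_{\alpha\nu}(z')t^\nu$ be given by Lemma \ref{weier}. We claim that
\[
y^\flat=\sum_{\alpha,\nu}a_{\alpha\nu}(z')\,y_{\alpha\nu}.
\]
The right-hand side has degree less than $e$ in $t$, and it differs from $\sum a_\alpha^\flat y_\alpha$ by $\Delta$ times a polynomial in $t$. Hence it has the properties which characterize $y^\flat$, and the claim follows.

Thus $\Gamma y^\flat$ lies in $M'\cdot\Hol(\{|z'|<\sigma'\})$, and it is bounded by $C\sup|f|$. After a dilation by $\sigma'$, the inductive hypothesis gives
\[
y^\flat=\sum_p h_p(z')Y_p,\qquad \sum_p\|Y_p\|\sup|h_p|\le C\sup|f|
\]
on a ball of fixed radius, with $Y_p\in M$ of bounded degree. (If $e=0$, then $y^\flat=0$.) Write $Y_p=Af_p$ with $f_p\in N$. By \eqref{cramer}, (C) and $\|\Delta\|\ge c_0$, the degree of $f_p$ is bounded and $\|f_p\|\le C\|Y_p\|$. Using \eqref{cramer} once more, we obtain
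\[
\Delta f=\Delta\Big(\sum_i q_ig_i+\sum_p h_pf_p\Big).
\]
Cancelling $\Delta$ finishes the proof.
\end{proof}

An invertible affine change of variables preserves degrees. So Theorem \ref{div} holds on every cell, with the same constants.

\section{The two exponents of a system}

We return to $T=P^t$ and $N=TR^J$. Let $\ell=\ell(n,K,m)$ be given by Theorem \ref{div}. By (A), we may take $\mu$ so large that every element of $N_\ell$ has a preimage of degree at most $\mu$. Then the function $b$ in \eqref{b} is finite. Using a fixed linear choice of preimages for the upper bound, and (C) for the lower bound, we get
\begin{equation}\label{bpoly}
c\jb\zeta^{-m}\le b(\zeta)\le C\jb\zeta^{\ell+\mu}.
\end{equation}
The next lemma shows that $b$ measures the size of holomorphic solutions on a cell.

\begin{lem}\label{local}
Let $0<\rho\le1$.
\begin{enumerate}
\item[(a)] There are $\rho'>0$ and $C$, independent of $\zeta$, such that every bounded $G\in N\cdot\Hol(E(\zeta,\rho))$ equals $TV$ on $E(\zeta,\rho')$, with $V$ holomorphic and $|V|\le Cb(\zeta)\sup|G|$.
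\item[(b)] There is $\mu(\rho)$, depending only on $\rho,n,J,K,m$, such that the following holds for $\mu\ge\mu(\rho)$. If every $g\in N_\ell$ with $\|g\|_\zeta\le1$ equals $TV$ on $E(\zeta,\rho)$ with $V$ holomorphic and $|V|\le A$, then $b(\zeta)\le\mu A$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Write $G=\sum h_ig_i$ by Theorem \ref{div}. Choose $v_i$ and $c_i$ for $g_i$ as in \eqref{b}, with $\|v_i\|_\zeta\le2b(\zeta)\|g_i\|_\zeta$. By the Schwarz lemma, $|c_i|\ge\frac12$ on $E(\zeta,1/(4\mu))$. Take $V=\sum h_iv_i/c_i$.

(b) Consider the module of pairs $(c,v)$ with $cg=A\,Tv$. By (A), it is generated in bounded degree. By (B) and Theorem \ref{div}, we have $(1,V/A)=\sum h_i\,(c_i,v_i)$ near $\zeta$, with pairs from this module. The pair $(c,v)=\sum h_i(\zeta)(c_i,v_i)$ has bounded degree and bounded norm $\|\cdot\|_\zeta$, and $c(\zeta)=1$. So $c$ and $Av$ are admissible in \eqref{b} when $\mu$ is large.
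\end{proof}

From now on we fix any integer $\mu\ge\mu(1/2)$. Theorems \ref{interior} and \ref{boundary} will show that $\gamma_0$ and $\gamma_1$ do not depend on this choice.

\begin{prop}\label{exp}
The numbers $\gamma_0$ and $\gamma_1$ exist and are rational, and $\gamma_1\le\gamma_0\le m$. For some $M$,
\begin{equation}\label{bM}
b(\zeta)\le C\jb\zeta^{-\gamma_0}\jb\eta^M\qquad(\zeta\in\C^n).
\end{equation}
\end{prop}
\begin{proof}
By the Tarski--Seidenberg theorem, $b$ is semialgebraic. So is
\[
F(\lambda,\tau)=\sup\{b(\zeta):|\eta|\le\lambda,\ \jb\zeta=\tau\}.
\]
By \eqref{bpoly} and \cite[Appendix A.2]{H3}, for each $\lambda\in[0,\infty]$ we have $F(\lambda,\tau)\approx\tau^{-\gamma(\lambda)}$ as $\tau\to\infty$, with $\gamma(\lambda)\le m$ rational. Then $\gamma_1=\gamma(\infty)$.

The graph of $F(\lambda,\cdot)$ is described by polynomials whose degrees are bounded independently of $\lambda$, and for large $\tau$ it lies in the zero set of a non-zero one. Hence $\gamma(\lambda)$ has bounded numerator and denominator. It is non-increasing, so it is constant for large finite $\lambda$, and this constant is $\gamma_0$. The function $\lambda\mapsto\sup_\tau\tau^{\gamma_0}F(\lambda,\tau)$ is finite, non-decreasing and semialgebraic. It therefore has polynomial growth, which gives \eqref{bM}.
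\end{proof}

\section{Division with support in a convex domain}

Throughout this section $\Omega$ is strongly convex and, after a translation, $0\in\Omega$. Put $H(\eta)=\sup_{x\in\Omega}(-x\cdot\eta)$. We write $e^{-H}$ for the function $z\mapsto e^{-H(\im z)}$. We prove the following result.

\begin{prop}\label{global}
Suppose that $b\le C\beta$, where $\beta(\zeta)=\jb\zeta^{-\gamma}\jb\eta^M$, and let $s\in\R$. Let $g\in\DO^K$ be such that $G=\check g\in N\cdot\Hol(\C^n)$. Then there is $\psi\in\DO^J$ with $T\check\psi=G$ and
\begin{equation}\label{syn}
\|\psi\|_{-s}^2\le C\int_{\C^n}\jb\zeta^{-2s}\beta^2|G|^2e^{-2H}\,\frac{d\xi\,d\eta}{\vartheta(\eta)}.
\end{equation}
If $s=0$, the same $\psi$ satisfies, for every $\alpha>0$,
\begin{equation}\label{synw}
\int_\Omega|\psi|^2d^{-\alpha}\,dx\le C\int_{\C^n}\jb\eta^{\alpha}\beta^2|G|^2e^{-2H}\,\frac{d\xi\,d\eta}{\vartheta(\eta)}.
\end{equation}
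The constants do not depend on $g$.
\end{prop}

Two lemmas are needed. The first attaches to each $\eta$ a small ellipsoid in $\Omega$, dual to the cell.

\begin{lem}\label{geo}
There are a smooth map $\eta\mapsto x_\eta\in\Omega$ and $r_1\in(0,\frac12]$ with the following properties. Put $X(\eta,y)=x_\eta+L(\eta)^{-1}y$ for $y\in\R^n$ with $|y|\le r_1$, and let $\Pi_\eta$ be the set of these points. Put $h(x,\eta)=H(\eta)+x\cdot\eta$.
\begin{enumerate}
\item[(a)] $\Pi_\eta\subset\Omega$, and $d\approx\jb\eta^{-1}$ on $\Pi_\eta$.
\item[(b)] The matrix $L(\eta)\,(\partial X/\partial\eta)\,L(\eta)$ is bounded.
\item[(c)] $0\le h(x,\im z)\le C$ for $x\in\Pi_\eta$ and $z\in E(\zeta,1/2)$.
\item[(d)] $\int_{\{\eta:\,x\in\Pi_\eta\}}\vartheta^{-1}d\eta\le C$ for all $x$.
\item[(e)] For $x\in\Omega$, the integral $\int e^{-2h(x,\eta)}\jb\eta^\alpha\vartheta^{-1}d\eta$ is at most $C$ if $\alpha<0$, and at most $Cd(x)^{-\alpha}$ if $\alpha>0$.
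\item[(f)] $\int_\Omega e^{-2h(x,\eta)}d(x)^\alpha dx\le C\jb\eta^{-\alpha}\vartheta(\eta)^{-1}$ for $\alpha\ge0$.
\end{enumerate}
\end{lem}
\begin{proof}
Write $t=|\eta|$ and $\omega=\eta/t$. The point $p=-\nabla H(\eta)$ is the point of $\partial\Omega$ with inner normal $\omega$, and $\omega\mapsto p$ is a diffeomorphism of the sphere onto $\partial\Omega$. Put $x_\eta=\tau(t)p$, where $\tau$ is smooth, vanishes near $0$, takes values in $[0,1)$, and equals $1-1/t$ for $t\ge2$. For bounded $\eta$, assertions (a)--(c) and (f) are clear when $r_1$ is small. So we prove them for large $t$.

If $r_1$ is small, the normal component of $X-p$ is comparable to $1/t$, and $|X-p|\le C(r_1t^{-1/2}+t^{-1})$. The domain lies on one side of its tangent plane at $p$, and contains a tangent ball of fixed radius. This gives (a).

We have $\partial x_\eta/\partial\eta=t^{-2}p\,\omega^t-\tau\nabla^2H$. The symmetric matrix $\nabla^2H$ is $O(1/t)$ and annihilates $\omega$. This gives (b) for $y=0$. Next, $L=l_1I+l_2\,\omega\omega^t$, where $l_1\approx t^{1/2}$ and $l_2\approx t$ are functions of $t$ with $tl_i'=O(l_i)$. If $\partial$ is the derivative along $t\omega$, or along a vector of length $t^{1/2}$ orthogonal to $\omega$, this formula shows that $L\,\partial(L^{-1})=-(\partial L)L^{-1}$ is bounded. So (b) holds for all $y$.

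The lower bound in (c) holds because $x\in\Omega$. Let $\eta'=\im z$. We have $h(x_{\eta'},\eta')=(1-\tau(|\eta'|))H(\eta')\le C$. By (b) and Lemma \ref{slow}, $|L(\eta')(x-x_{\eta'})|\le C$. Since $|L(\eta')^{-1}\eta'|\le1$, the upper bound follows.

For $x\in\Omega$, let $\omega_x$ be the inner normal at a boundary point nearest to $x$. Since $\Omega$ lies in a tangent ball of fixed radius at $p$,
\begin{equation}\label{hlow}
h(x,\eta)=(x-p)\cdot\eta\ge ct\big(d(x)+|x-p|^2\big)\ge c't\big(d(x)+|\omega-\omega_x|^2\big).
\end{equation}
If $x\in\Pi_\eta$, then (a), (c) and \eqref{hlow} give $\jb\eta\approx1/d(x)$ and $t|\omega-\omega_x|^2\le C$. The set of such $\eta$ has volume $O(d(x)^{-(n+1)/2})$, which proves (d). By \eqref{hlow} and polar coordinates, the integral in (e) is at most $C\int_0^\infty\jb t^{\alpha-1}e^{-ctd(x)}dt$, which proves (e). Finally, $e^{-h}d^\alpha\le Ct^{-\alpha}$. Integrating in the normal and tangential directions at $p$ gives $\int_\Omega e^{-h}dx\le Ct^{-1}t^{-(n-1)/2}$, and (f) follows.
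\end{proof}

In the second lemma we consider $\C^J$-valued $(q,0)$-forms $F(\zeta,z)$ in $\zeta$, whose coefficients are holomorphic in $\zeta$ and polynomial in $z$. The \emph{size} of $F$ on a ball is the supremum of its coefficients, for $\zeta$ in that ball and $z\in\B$. We call $F$ a \emph{cycle} if $T(z)\,\iota F=0$ when $q\ge1$, and if $T(\zeta)F(\zeta,\zeta)=0$ when $q=0$.

\begin{lem}\label{koszul}
Let $F$ be a cycle on $\B$, of degree at most $k$ in $z$. There is a $(q+1,0)$-form $F'$ on $\varepsilon\B$, of degree at most $k'$ in $z$, such that $T(z)(F-\iota F')=0$. The size of $F'$ is at most $C$ times that of $F$. Here $k',\varepsilon,C$ depend only on $n,J,K,m,k$.
\end{lem}
\begin{proof}
Being a cycle is a linear system for the coefficients of $F$. Its matrix is polynomial in $\zeta$, of bounded size and degree. By (A), (B) and Theorem \ref{div}, we have $F=\sum h_i(\zeta)F_i$ on $\varepsilon\B$. Here the $F_i$ are polynomial cycles of bounded degree, and the estimate of that theorem holds.

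Use $w=\zeta-z$ and $z$ as independent variables. On polynomial $(q,0)$-forms homogeneous of degree $j$ in $w$, put $\kappa=(2\pi i(j+q))^{-1}d_w$, with $\kappa=0$ if $j=q=0$. By Cartan's formula, $\iota\kappa+\kappa\iota$ is the identity, except on $0$-forms independent of $w$, where it vanishes. Also $\kappa$ commutes with multiplication by $T(z)$. Hence $T(z)(F_i-\iota\kappa F_i)$ equals $\kappa\,T(z)\iota F_i=0$ if $q\ge1$, and equals $T(z)F_i(z,z)=0$ if $q=0$. Take $F'=\sum h_i\,\kappa F_i$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{global}}]
Put $G^*(\zeta)=\sup_{E(\zeta,1/4)}|G|e^{-H}$. By the Paley--Wiener theorem, $G^*$ decreases rapidly. By Lemma \ref{geo}(c),
\begin{equation}\label{gauge}
e^{-H(\im z)}\approx|e^{-ix_\eta\cdot z}|\qquad(z\in E(\zeta,1/2)).
\end{equation}
So Lemmas \ref{local}(a) and \ref{koszul} remain valid on cells with the weight $e^{-H}$: we multiply by this exponential, apply the lemma and divide again. A form is \emph{measured at $a$} by pulling it back under $w\mapsto a+L(\im a)w$, in both $\zeta$ and $z$. The operator $\iota$ commutes with this pull-back. By Lemma \ref{slow} and (C), measuring at nearby points gives equivalent sizes.

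\smallskip
\emph{Step 1. A closed form.} Fix $\rho>0$ so small that $\zeta\in E(a,\rho)$ implies $E(a,\rho)\subseteq E(\zeta,1/4)$. Put $m_a=\beta(a)\sup_{E(a,\rho)}|G|e^{-H}$. By Lemma \ref{local}(a), there are holomorphic functions $F^0_a$ on cells $E(a,\rho_0)$ such that
\[
T(\zeta)F_a^0(\zeta)=G(\zeta),\qquad |F^0_a|e^{-H}\le Cm_a.
\]
We use a partition of unity $\{\chi_a\}$ with supports in the cells $E(a,\rho_*)$, where $\rho_*$ is chosen below. We consider only tuples $(a_0,\dots,a_q)$ for which these cells have a common point. Let $\delta$ be the \v Cech coboundary.

For $q\le n$ we construct $(q,0)$-forms $F^q_{a_0\dots a_q}$ on $E(a_0,\rho_q)$, of bounded degree in $z$, such that
\begin{equation}\label{cech}
T(z)\,\iota F^{q+1}=T(z)\,\delta F^q\qquad(0\le q<n).
\end{equation}
Measured at $a_0$ and multiplied by $e^{-H(\im\zeta)}$, they will be bounded by $C\max_im_{a_i}$. Suppose that $F^q$ has been found. By Lemma \ref{slow}, there is a constant $C_0$ such that $(\delta F^q)_{a_0\dots a_{q+1}}$ is defined on $E(a_0,\rho_q/C_0)$, provided that $\rho_*\le\rho_q/C_0$. It is a cycle. For $q=0$ this is clear, and for $q\ge1$ it follows from \eqref{cech} and $\delta^2=0$. Lemma \ref{koszul} now gives $F^{q+1}$, with $\rho_{q+1}=\varepsilon\rho_q/C_0$. The radii $\rho_q$ do not depend on $\rho_*$, so we may take $\rho_*=\rho_n/C_0$.

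Define $\Phi=\sum_{q=0}^n\Phi^q$ by
\[
\Phi^q=(-1)^{q(q+1)/2}\sum\chi_{a_0}\,\db\chi_{a_1}\wedge\dots\wedge\db\chi_{a_q}\wedge F^q_{a_0\dots a_q}.
\]
We have $\sum\chi_a=1$ and $\sum\db\chi_a=0$. So applying $\db$ to the displayed sum gives the corresponding sum for the cochain $\delta F^q$. By \eqref{cech}, it follows that $\nabla_z(T(z)\Phi)=0$. The value of $T(z)\Phi^0$ at $\zeta=z$ is $G(z)$. Measured at $\zeta$, the form $\Phi$ is bounded by $C\beta(\zeta)G^*(\zeta)e^{H(\eta)}$.

\smallskip
\emph{Step 2. The solution.} Let $k$ be the least integer with $k\ge\max(s,0)$. For $|y|\le r_1$, put
\[
Q_y=-\frac1{2\pi}\sum_jX_j(\eta,y)\,d\zeta_j,\qquad Q'=-\frac1{2\pi i\jb\zeta^2}\sum_j\bar\zeta_j\,d\zeta_j.
\]
Then $\iota Q_y=iX(\eta,y)\cdot(z-\zeta)$ and $1+\iota Q'=\pi_\zeta(z)$. The form
\[
\Psi_y=\Phi\wedge\exp(\nabla_zQ_y)\wedge(1+\nabla_zQ')^{k+n}
\]
decreases rapidly in $\zeta$, by Lemma \ref{geo}(c). The form $T(z)\Psi_y$ is $\nabla_z$-closed. Fix a smooth $\theta\ge0$ with integral $1$, supported in $|y|<r_1$. By \eqref{BA},
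\[
G(z)=T(z)W(z),\qquad W(z)=\int\theta(y)\int_{\C^n}\Psi_y^n\,dy .
\]

Measured at $\zeta$, the forms $\db Q_y$, $\db Q'$ and the polynomial $\pi_\zeta$ are bounded. For $\db Q_y$ this is Lemma \ref{geo}(b). Hence
\[
\Psi_y^n=\pi_\zeta(z)^k\,e^{iX(\eta,y)\cdot(z-\zeta)}\,Y_\zeta\big(y,L(\eta)^{-1}(z-\zeta)\big)\,\vartheta(\eta)^{-2}\,d\xi\,d\eta,
\]
where $Y_\zeta$ is a polynomial of bounded degree whose coefficients are $O(\beta G^*e^{H})$. We expand $\pi_\zeta(z)^k$ in powers of $z$ and integrate in $y$. This gives $W=\sum_{|\nu|\le k}z^\nu W_\nu$, with
\begin{equation}\label{atoms}
W_\nu(z)=\sum_j\int_{\C^n}A_{\nu j}(\zeta)\,e^{ix_\eta\cdot(z-\zeta)}\,\check\theta_j\big(L(\eta)^{-1}(z-\zeta)\big)\,d\xi\,d\eta .
\end{equation}
Here the $\theta_j$ are finitely many fixed test functions supported in $|y|<r_1$, and
\[
|A_{\nu j}(\zeta)|\le C\jb\zeta^{-k}\beta(\zeta)G^*(\zeta)e^{H(\eta)}\vartheta(\eta)^{-2}.
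\]

\smallskip
\emph{Step 3. The estimate.} The integrand in \eqref{atoms} is the transform of a test function supported in $\Pi_\eta$. So its integral in $\xi$, summed over $j$, is the transform of a function $\psi_{\nu,\eta}$ supported in $\Pi_\eta$. For real $z$ we have $|e^{ix_\eta\cdot(z-\zeta)}|\approx e^{-H(\eta)}$. The factor $\check\theta_j$ decreases rapidly in $L(\eta)^{-1}(z-\xi)$, because $|L(\eta)^{-1}\eta|\le1$. By \eqref{peetre} and Young's inequality, for every $\sigma\ge0$,
\begin{equation}\label{fixedeta}
\|\psi_{\nu,\eta}\|_\sigma^2\le C\vartheta(\eta)^{-2}\int\jb\zeta^{2\sigma-2k}\beta^2\,(G^*)^2\,d\xi .
\end{equation}

Put $\psi_\nu=\int\psi_{\nu,\eta}\,d\eta$. By Lemma \ref{geo}(d) and the Cauchy--Schwarz inequality,
\begin{equation}\label{overlap}
|\psi_\nu(x)|^2\le C\int|\psi_{\nu,\eta}(x)|^2\vartheta(\eta)\,d\eta .
\end{equation}
The same holds for any derivative, and for the difference of its values at two points. Using the Slobodeckij form of the norm, we get $\|\psi_\nu\|_\sigma^2\le C\int\|\psi_{\nu,\eta}\|_\sigma^2\,\vartheta\,d\eta$. This is finite for all $\sigma$, so $\psi=\sum(-D)^\nu\psi_\nu$ belongs to $\DO^J$, and $\check\psi=W$.

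Taking $\sigma=k-s$ gives \eqref{syn}, with $G^*$ in place of $|G|e^{-H}$. If $s=0$, then $k=0$, and \eqref{fixedeta}, \eqref{overlap} and Lemma \ref{geo}(a) give \eqref{synw} in the same form. Finally, by \eqref{gauge} and the mean value inequality, $G^*(\zeta)^2$ is at most a constant times the mean of $|G|^2e^{-2H}$ over $E(\zeta,1/2)$. By Lemma \ref{slow} and Fubini's theorem, we may therefore replace $G^*$ by $|G|e^{-H}$ in both integrals.
\end{proof}

\section{Optimal regularity}

We can now state and prove the main results.

\begin{thm}\label{interior}
Let $\Omega\subseteq\R^n$ be a non-empty convex open set, and let $s,\gamma\in\R$. The system \eqref{sys} has a solution $u\in H^{s+\gamma}_{\rm loc}(\Omega)^K$ for every compatible $f\in H^s_{\rm loc}(\Omega)^J$ if and only if $\gamma\le\gamma_0$.
\end{thm}

\begin{thm}\label{boundary}
Let $\Omega$ be strongly convex, and let $s\in\R$.
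\begin{enumerate}
\item[(1)] If $\gamma<\gamma_1$, then \eqref{sys} has a solution $u\in H^{s+\gamma}(\Omega)^K$ for every compatible $f\in H^s(\Omega)^J$.
\item[(2)] If $\gamma>\gamma_1$, the set of $f\in H^s(\Omega)^J$ which admit such a solution is not closed. In particular, it omits some compatible $f$.
\item[(3)] Let $\alpha>0$. Then \eqref{sys} has a solution in $L^2(\Omega,d^\alpha)^K$ for every compatible $f\in L^2(\Omega,d^\alpha)^J$ if and only if $\gamma_1\ge0$.
\end{enumerate}
\end{thm}

\begin{cor}\label{closed}
The maximal operator defined by $P(D)$ in $L^2$ of a strongly convex domain has closed range if $\gamma_1>0$. It does not have closed range if $\gamma_1<0$.
\end{cor}

The corollary is the case $s=\gamma=0$ of (1) and (2). In the next two lemmas $\Omega$ is strongly convex.

\begin{lem}\label{ana}
Let $\sigma\in\R$, $\alpha>0$ and $g\in C_c^\infty(\Omega)$. Then
\[
\int\jb\zeta^{2\sigma}\jb\eta^{-\alpha}|\check g|^2e^{-2H}\frac{d\xi\,d\eta}{\vartheta}\le C\|g\|_\sigma^2,\qquad
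\int\jb\eta^{\alpha}|\check g|^2e^{-2H}\frac{d\xi\,d\eta}{\vartheta}\le C\int_\Omega|g|^2d^{-\alpha}dx.
\]
\end{lem}
\begin{proof}
Plancherel's theorem in $\xi$ and Lemma \ref{geo}(e) give the second inequality. They also give the first one for $\sigma=0$ and all $g\in L^2(\Omega)$. If $\sigma$ is a positive integer, apply this to the derivatives of $g\in H^\sigma_{\overline\Omega}$. If $\sigma$ is a negative integer, then $g\in H^\sigma_{\overline\Omega}$ is a functional on $H^{|\sigma|}(\Omega)$. So $g=\sum_{|\nu|\le|\sigma|}D^\nu g_\nu$, with $g_\nu\in L^2$ supported in $\overline\Omega$ and $\|g_\nu\|_0\le C\|g\|_\sigma$, and we apply the case $\sigma=0$ to each $g_\nu$. Interpolation gives the remaining values of $\sigma$.
\end{proof}

\begin{lem}\label{pair}
Let $f$ be compatible, and belong to $H^s(\Omega)^J$ or to $L^2(\Omega,d^\alpha)^J$. If $\varphi,\psi\in\DO^J$ and $T\check\varphi=T\check\psi$, then $\langle f,\varphi\rangle=\langle f,\psi\rangle$.
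\end{lem}
\begin{proof}
We may assume that $\ker T\ne0$. Let the columns of $S$ generate $\ker T$, so that $S^t(D)f=0$. By (B) and \eqref{bpoly}, Proposition \ref{global} applies to $S$ in place of $T$, with $g=\varphi-\psi$. It gives $\varphi-\psi=S(-D)\phi$, where the entries of $\phi$ lie in $\DO$. Since $\phi$ vanishes to infinite order on $\partial\Omega$, it is a limit of test functions in $\Omega$. The convergence holds for all derivatives, even after multiplication by negative powers of $d$. Hence $\langle f,S(-D)\phi\rangle=0$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{boundary}}]
\emph{Existence.} Let $\gamma<\gamma_1$ and $\varphi\in C_c^\infty(\Omega)^J$. Apply Proposition \ref{global} to $g=T(-D)\varphi$, with
\[
\beta=\jb\zeta^{-\gamma_1}\le\jb\zeta^{-\gamma}\jb\eta^{\gamma-\gamma_1}.
\]
By Lemma \ref{ana}, $\|\psi\|_{-s}\le C\|g\|_{-s-\gamma}$. So by Lemma \ref{pair},
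\begin{equation}\label{dual}
|\langle f,\varphi\rangle|=|\langle f,\psi\rangle|\le C\|f\|_{H^s(\Omega)}\|T(-D)\varphi\|_{-s-\gamma}.
\end{equation}
The Hahn--Banach theorem gives $u\in H^{s+\gamma}(\R^n)^K$ with $\langle u,T(-D)\varphi\rangle=\langle f,\varphi\rangle$ for all such $\varphi$. This proves (1). If $\gamma_1\ge0$, we take $\beta=1$ and use \eqref{synw} with the second inequality of Lemma \ref{ana}. The same argument then gives a solution in (3).

\smallskip
\emph{Sharpness.} Suppose that the set in (2) is closed for some $\gamma$. By the open mapping theorem, each $f$ in it has a solution with $\|u\|_{H^{s+\gamma}(\Omega)}\le C\|f\|_{H^s(\Omega)}$. So for $\varphi\in C_c^\infty(\Omega)^J$, the functional $f\mapsto\langle f,\varphi\rangle$ on this set has norm at most $C\|T(-D)\varphi\|_{-s-\gamma}$. Extend it to $H^s(\Omega)^J$, and test the extension on the columns of $P(z)e^{ix\cdot z}$. We obtain $\psi$, supported in $\overline\Omega$, with
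\begin{equation}\label{lift}
T\check\psi=T\check\varphi,\qquad\|\psi\|_{-s}\le C\|T(-D)\varphi\|_{-s-\gamma}.
\end{equation}

Fix $\zeta$, and let $g=Tv\in N_\ell$ satisfy $\|g\|_\zeta\le1$. Take an integer $k\ge|s+\gamma|$, and $\theta$ as in the proof of Proposition \ref{global}. Put
\[
e_\zeta(z)=\pi_\zeta(z)^k\,e^{ix_\eta\cdot(z-\zeta)}\,\check\theta\big(L(\eta)^{-1}(z-\zeta)\big).
\]
Then $ve_\zeta=\check\varphi$ for a test function $\varphi$ supported in $\Pi_\eta$, and $T\check\varphi=ge_\zeta$. By \eqref{peetre},
\begin{equation}\label{test}
\|T(-D)\varphi\|_{-s-\gamma}\le C\jb\zeta^{-s-\gamma}\vartheta(\eta)^{1/2}e^{-H(\eta)}.
\end{equation}
We have $|\check\theta(w)-1|\le e^{1/4}-1<\frac12$ for $|w|\le\frac12$. Together with \eqref{gauge}, this gives
\begin{equation}\label{elow}
|e_\zeta(z)|\ge c\,e^{H(\im z)-H(\eta)}\qquad(z\in E(\zeta,1/2)).
\end{equation}

Next,
\begin{equation}\label{expo}
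\|e^{ix\cdot z}\|_{H^s(\Omega)}\le C\jb z^s\vartheta(\im z)^{-1/2}e^{H(\im z)}.
\end{equation}
For $s=0$ this is Lemma \ref{geo}(f). For positive integers it follows by differentiation. For negative integers it follows from the identity $e^{ix\cdot z}=\pi_z(D)^{|s|}e^{ix\cdot z}$ and the bound on the coefficients of $\pi_z^{|s|}$. Interpolation gives the other values of $s$.

By \eqref{lift}--\eqref{expo}, the function $V=\check\psi/e_\zeta$ satisfies $TV=g$ and $|V|\le C\jb\zeta^{-\gamma}$ on $E(\zeta,1/2)$. Lemma \ref{local}(b) gives $b(\zeta)\le C\jb\zeta^{-\gamma}$, that is, $\gamma\le\gamma_1$. Since the compatible $f$ form a closed subspace, (2) follows.

For the necessity in (3), we repeat this argument with $s=\gamma=k=0$, using the duality of $L^2(\Omega,d^\alpha)$ and $L^2(\Omega,d^{-\alpha})$. By Lemma \ref{geo}(a), the right-hand side of \eqref{test} acquires a factor $\jb\eta^{\alpha/2}$. By Lemma \ref{geo}(f), that of \eqref{expo} acquires a factor $\jb{\im z}^{-\alpha/2}$. These cancel, and so $b$ is bounded.
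\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{interior}}]
\emph{Existence.} It suffices to treat $\gamma=\gamma_0$. Exhaust $\Omega$ by strongly convex domains $\Omega_1\Subset\Omega_2\Subset\cdots$. The corresponding functions satisfy $H_j(\eta)\le H_{j+1}(\eta)-c_j|\eta|$ with $c_j>0$.

Let $\varphi\in C_c^\infty(\Omega_j)^J$. Apply Proposition \ref{global} in $\Omega_{j+1}$, with the majorant in \eqref{bM}, and then Lemma \ref{ana} in $\Omega_j$. The factor $e^{-2c_j|\eta|}$ absorbs every power of $\jb\eta$. We thus obtain \eqref{dual} with $\gamma=\gamma_0$, and with the norm of $f$ taken on $\Omega_{j+1}$. Hence there is $u_j\in H^{s+\gamma}(\R^n)^K$ with $P(D)u_j=f$ in $\Omega_j$.

The difference $u_{j+1}-u_j$ solves the homogeneous system in $\Omega_j$. On a convex set, the exponential polynomial solutions are dense among the smooth solutions \cite[Theorem 7.6.14]{H2}. After mollifying, we therefore find an exponential polynomial solution $p_j$ such that $u_{j+1}-u_j-p_j$ has norm at most $2^{-j}$ in $H^{s+\gamma}(\Omega_{j-1})$, for $j\geq2$. The sequence $u_j-p_2-\dots-p_{j-1}$ converges in $H^{s+\gamma}_{\rm loc}(\Omega)$ to a solution.

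\smallskip
\emph{Sharpness.} Suppose that every compatible $f\in H^s_{\rm loc}$ has a solution in $H^{s+\gamma}_{\rm loc}$, and fix a ball $\Omega'\Subset\Omega$. By the open mapping theorem for Fr\'echet spaces, there is $\chi\in C_c^\infty(\Omega)$ such that
\[
|\langle f,\varphi\rangle|\le C\|\chi f\|_s\|T(-D)\varphi\|_{-s-\gamma}
\]
for all compatible $f$ and all $\varphi\in C_c^\infty(\Omega')^J$. As before we obtain \eqref{lift}, now with $\psi$ supported in $\operatorname{supp}\chi$. Use \eqref{test} and \eqref{elow} for $\Omega'$, and \eqref{expo} for a ball containing $\operatorname{supp}\chi$ in its interior. This yields $b(\zeta)\le Ce^{C|\eta|}\jb\zeta^{-\gamma}$. Hence $\gamma\le\gamma_0$.
\end{proof}

\section{Application to particular systems}\label{examples}

The exponents do not depend on $\mu$. So in computing them we may use Lemma \ref{local}(b) with any fixed radius.

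\subsection{Example (A single operator)}
If $J=K=1$, then (C) gives $b(\zeta)\approx1/\|P\|_\zeta$. On each strip this is comparable to $1/\widetilde P(\xi)$. So Theorem \ref{interior} reduces to H\"ormander's criterion.

\subsection{Example (Simple characteristics)}
Let $P$ be homogeneous of degree one and \emph{elliptic}, that is, let $P(\xi)$ be injective for real $\xi\ne0$. A point $\zeta_0\ne0$ of $\C^n$ is \emph{characteristic} if $P(\zeta_0)$ is not injective. Conditions like the one in the next proposition appear in \cite{GS}.

\begin{prop}\label{simple}
For such a system, $\gamma_0=1$. Suppose in addition that characteristic points exist, and that near each of them, say $\zeta_0$, invertible holomorphic matrices on both sides bring $T$ to the form $I_{K-1}\oplus(w_1,\dots,w_c)$ with $c\ge2$. Suppose that the $w_j$ vanish at $\zeta_0$ with independent differentials, and that these do not all annihilate $\im\zeta_0$. Then $\gamma_1=1/2$.
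\end{prop}
\begin{proof}
Let $t=|\zeta|$ be large. If $\zeta/t$ stays away from the characteristic points, then $T$ has a holomorphic right inverse of norm $O(1/t)$ on a cell of small fixed radius. So $b(\zeta)\le C/t$. This covers every strip, and $\gamma_0=1$.

Now let $\zeta/t$ be close to a characteristic point $\zeta_0$ of norm one. By ellipticity, $|\eta|\approx t$. We divide the variables by $t$, which multiplies solutions by $t$. A cell of small radius $\rho$ becomes comparable to the tube of points $\zeta/t+\tau\omega+y$, where
\[
\omega=\eta/|\eta|,\qquad |\tau|<\rho,\qquad y\cdot\omega=0,\qquad |y|<\rho t^{-1/2}.
\]
We may assume that $\partial w_1/\partial\tau\ne0$. If $\zeta/t$ is close enough to $\zeta_0$, the hypersurface $w_1=0$ is a graph $\tau=\tau(y)$ with $|\tau(y)|<\rho/2$. Let $G$ be in the ideal of the $w_j$, with $|G|\le1$ on the tube. Let $G'$ and $w_j'$ be the restrictions to this graph, regarded as functions of $y$. Then $G-G'$ and $w_j-w_j'$ are bounded multiples of $w_1$.

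As functions of $t^{1/2}y$, the functions $t^{1/2}w_2',\dots,t^{1/2}w_c'$ have bounded and uniformly independent differentials. On a smaller ball, either one of them is bounded below, or they are part of a coordinate system centred at a nearby common zero. In the first case we divide by that function, and in the second we use Taylor's formula. In both cases $G'=\sum_{j\ge2}w_j'V_j$ with $|V_j|\le Ct^{1/2}$. Hence $G$ is a combination of the $w_j$ with coefficients $O(t^{1/2})$. Undoing the dilation and using compactness, we get $b(\zeta)\le Ct^{-1/2}$.

For the converse, take $\zeta=t\zeta_0$ and $G=w_2'$, which is $O(t^{-1/2})$ on the tube. If $G=\sum w_jV_j$, then comparing differentials at $\zeta_0$ gives $V_2(\zeta_0)=1$. By Lemma \ref{local}(a), $t^{1/2}b(\zeta)$ is bounded below.
\end{proof}

For the Cauchy--Riemann system on $\C^q$ with $q\ge2$, the matrix $T$ is a row of $q$ independent linear forms without a common real zero other than the origin. The proposition applies, and $\gamma_1=1/2$ agrees with Kohn's exponent \cite{K}.

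For the Cauchy--Fueter system in $q\ge2$ quaternionic variables, $T$ is a $2\times2q$ matrix whose entries $z_{ij}$ are linear coordinates on $\C^{4q}$. The characteristic points are the matrices $\zeta_0=a\otimes a'$ of rank one. Complex conjugation replaces $a$ and $a'$ by vectors orthogonal to them, so the system is elliptic. Where $z_{11}\ne0$, elimination gives the required form, with $w_j=z_{2j}-z_{21}z_{1j}/z_{11}$ for $2\le j\le2q$. The other charts are alike. The tangent space to the characteristic set at $\zeta_0$ consists of the matrices $a\otimes v'+v\otimes a'$. It contains $\zeta_0$ but not $\bar\zeta_0$, so it does not contain $\im\zeta_0$. We obtain the following result.

\begin{cor}
On a strongly convex domain in $\mathbb H^q$, $q\ge2$, the Cauchy--Fueter system has a solution in $H^{s+\gamma}(\Omega)$ for every compatible $f\in H^s(\Omega)$ if $\gamma<1/2$. This fails if $\gamma>1/2$.
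\end{cor}

\subsection{Example (Loss at the boundary)}
On $\C^4$ put $w_1=z_1+iz_2$, $w_2=z_3+iz_4$ and $w'=z_1-iz_2$. Let $\mathcal N$ be the nilpotent Jordan block of size $K$, and let
\[
T=\big(w_1I,\ w_2I+w'\mathcal N\big).
\]
This system is elliptic of first order, so $\gamma_0=1$. Choose a vector $e$ with $\mathcal N^{K-1}e\ne0$, and put
\[
v=\sum_{j=0}^{K-1}(-w')^jw_2^{K-1-j}\mathcal N^je .
\]
Then $G=w_2^Ke=(w_2I+w'\mathcal N)v$ belongs to $N$. At $\zeta=t(1,i,0,0)$ we have $w_1=w_2=0$ and $w'=2t$, and $\|G\|_\zeta\approx t^{K/2}$. If $T(V_1,V_2)=G$ near $\zeta$, then $V_2=v$ on $w_1=0$. So $|V_2(\zeta)|\approx t^{K-1}$, and Lemma \ref{local}(a) gives
\[
\gamma_1\le1-K/2.
\]
Thus a system may gain a full derivative in the interior and lose arbitrarily many at the boundary. For $K\ge3$, Corollary \ref{closed} shows that its range in $L^2$ is not closed on any strongly convex domain in $\R^4$. This is a quantitative form of the phenomenon found in \cite{Sw}.

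\end{document}
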